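\documentclass[12pt, letterpaper, oneside, reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\fd}{\downarrow}
\newcommand{\pl}{\operatorname{pl}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\hc}{\widehat\chi}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{propo}[theor]{Proposition}
\newtheorem{corol}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Nonvanishing and asymptotics of plethysm coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the plethysm
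$s_\mu[s_\nu]$, where $|\mu|=a$ and $|\nu|=b$. For an absolute constant
$\eta>0$ and for all $\mu,\nu$, this plethysm contains every $s_\la$ of
degree $ab$ such that $\la$ has at most $\eta a^{1-1/b}$ rows and columns.
The bound is optimal up to the value of $\eta$. In the same range we give a
convergent expansion for the logarithm of the multiplicity. Two consequences
follow. For fixed $b\ge3$ and large $a$, almost all Schur functions of degree
$ab$ occur in every such plethysm. For odd $b\ge3$, the least degree of an
invariant of forms of degree $b$ in $m$ variables is of order $m^{b/(b-1)}$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The proofs in this paper are complete, apart from standard facts about
symmetric functions and characters, for which we refer to \cite{Ma}, and one
theorem of Erd\H os and Lehner.

In 1936 D.~E.~Littlewood \cite{Li} introduced plethysm as a tool for counting
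invariants and covariants of forms. Let $\mu\vdash a$, $\nu\vdash b$ and
$n=ab$. The plethysm coefficients are defined by
\begin{equation}
s_\mu[s_\nu]=\sum_{\la\vdash n}\pl(\la;\mu,\nu)\,s_\la .
\end{equation}
They are the multiplicities in the composition of two Schur functors, for
instance in $\operatorname{Sym}^a(\operatorname{Sym}^bV)$. To interpret them
combinatorially is Problem~9 of Stanley \cite{St}. To decide whether they
vanish is NP-hard, even for $b=3$ \cite{FI}. It remains to ask for large
regions in which they do not vanish, and for their size there. Questions of
this kind are surveyed in \cite{Pa}. We answer them for all diagrams without
long rows and columns, and we determine, up to a constant factor, how long the
rows and columns may be.

We use a generating function related to the factorial Schur Q-functions of
V.~Ivanov \cite{Iv} and their linear prototypes, the shifted Schur functions
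of A.~Okounkov and G.~Olshanski \cite{OO}. When ordinary powers are replaced
by generalized powers, normalized skew dimensions and characters become values
of interpolation functions, which make sense at complex points. The generating
function of these values is a ratio of two determinants. We interpolate its
entries by generalized powers of one holomorphic function and estimate the
determinant away from the integer nodes. This controls the cancellations in
the character sum for $\pl(\la;\mu,\nu)$.

Earlier nonvanishing theorems treat special shapes: for diagrams with even
rows, see \cite{BCI}; for diagrams with a very long first row, see \cite{BIP};
for the extremal constituents in the dominance order, see \cite{PW}.
Asymptotic formulas with $a$ fixed and $b\to\infty$ are studied in
\cite{Ho}, \cite{KM}. The closest result known to us concerns Kronecker
coefficients. Z.~Slonim \cite{Sl} found their asymptotics for three characters
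of nearly maximal degree, for three staircases and for three squares. For
plethysm with $a\to\infty$ we know of no such result.

Write $f^\la$ for the dimension of the irreducible $S(n)$-module $\la$, and put
$L(\la)=\max(\la_1,\ell(\la))$. Our main results are as follows.
\begin{itemize}
\item There is an absolute constant $\eta>0$ such that $\pl(\la;\mu,\nu)>0$
whenever
$$
L(\la)\,L(\mu)^{1/b}\le\eta a .
$$
In particular, this holds for all $\mu,\nu$ if $L(\la)\le\eta a^{1-1/b}$. The
last statement is false with $7$ in place of $\eta$ (Section~\ref{s-plet}).
\item In the same range
$$
\pl(\la;\mu,\nu)=\frac{f^\la f^\mu (f^\nu)^a}{a!\,(b!)^a}\,
\exp(\om_1+\om_2+\cdots),
$$
where the $\om_r$ are explicit and decrease at least geometrically in the sense
of Theorem~\ref{t-main} (Section~\ref{s-plet}).
\item If $3\le b\le(\eta/e)\sqrt n/\log n$, then almost all $s_\la$ of degree
$n$ occur in all the plethysms $s_\mu[s_\nu]$. This range of $b$ is also
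optimal up to a constant factor (Section~\ref{s-plet}).
\end{itemize}

The case $\mu=(a)$, $\nu=(b)$ with a rectangular $\la$ is the classical problem
of counting the invariants of degree $a$ of forms of degree $b$ in $m$
variables. The set of their degrees is studied in \cite{BI}. For even $b$ its
least positive element is $m$, see \cite{Ho}. For odd $b\ge3$ we show in
Section~\ref{s-inva} that it is of order $m^{b/(b-1)}$ as $m\to\infty$. As far
as we know, this order had not been determined. For every $b\ge3$ we also show
that, from this order on, all degrees allowed by divisibility occur.

The constant $\eta$ is effective but very small. We say nothing about diagrams
outside the stated range, and we give no combinatorial rule.

Sections~\ref{s-gene}--\ref{s-cumu} are auxiliary. They contain a bound on
characters of the kind proved by L.~Teyssier \cite{Te}, after the works
\cite{Bi}, \cite{RS}, \cite{FS}; we do not claim such bounds as new. Cumulants
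of characters were studied by P.~\'Sniady \cite{Sn}. The elimination in
Section~\ref{s-Vand} is a variant of Rutishauser's quotient-difference
algorithm \cite{Ru}, and we estimate it by Cauchy's method of majorants. The
polymer technique of Section~\ref{s-wrea} comes from statistical mechanics
\cite{GK}, \cite{KP}, \cite{Do}.

\section{Notation and definitions}\label{s-nota}

\begin{defin}
The \emph{width} of a partition $\la$ is $L(\la)=\max(\la_1,\ell(\la))$. Thus
$L(\la)^2\ge|\la|$. For a partition $\rho$ with $m_j$ parts equal to $j$, put
$z_\rho=\prod_j j^{m_j}m_j!$.
\end{defin}

\begin{defin}
For a permutation $\si$, let $\|\si\|$ be the number of points that it moves,
and let $|\si|$ be the least number of transpositions with product $\si$. Then
$\|\si\|\le2|\si|$. For $\la\vdash n$, let $\hc^\la=\chi^\la/f^\la$ be the
normalized irreducible character of $S(n)$. If $\rho$ has no parts equal to
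$1$, then $\hc^\la(\rho)$ is its value on a permutation whose nontrivial cycles
have lengths $\rho_1,\rho_2,\dots$.
\end{defin}

\begin{defin}
Put $(x\fd j)=x(x-1)\cdots(x-j+1)$. The \emph{generalized powers} attached to a
function $Y$ are
$$
(x\mid Y)^j=Y(x)Y(x-1)\cdots Y(x-j+1),\qquad (x\mid Y)^0=1 .
$$
For $\la\vdash n$ and $\rho\vdash k$ without parts equal to $1$, put
$\Ch_\rho(\la)=(n\fd k)\hc^\la(\rho)$. For $k>n$ this is understood to be zero.
\end{defin}

\begin{defin}\label{d-type}
Let $M$ be a function on the subsets of a finite set $\cC$, with
$M(\varnothing)=1$. Its \emph{cumulants} $M^{\mathrm c}$ are defined on nonempty
subsets by
$$
M(B)=\sum_{\pi}\prod_{D\in\pi}M^{\mathrm c}(D),
$$
where $\pi$ runs over the set partitions of $B$. Let $J$ be a nonnegative
function on pairs of distinct elements of $\cC$. Denote by $\cT_J(B)$ the sum,
over all trees with vertex set $B$, of the product of $J$ over the edges. We say
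that $M$ has \emph{type} $(u,J)$ if for all nonempty $B$
$$
|M^{\mathrm c}(B)|\le\cT_J(B)\prod_{c\in B}u(c).
$$
\end{defin}

We will use Cayley's formula: if $J(c,d)=y_cy_d$ and $|B|=\ell$, then
$\cT_J(B)=\bigl(\prod_{c\in B} y_c\bigr)\bigl(\sum_{c\in B} y_c\bigr)^{\ell-2}$.
In particular, $\cT_{1/n}(B)=\ell^{\ell-2}n^{1-\ell}$.

\begin{propo}\label{p-prod}
Let $q_i\colon\cC_i\to\cA$ be finitely many maps of finite sets, and let $M_i$ be
a function of type $(u_i,J_i)$ on the subsets of $\cC_i$. Then
$M(B)=\prod_iM_i(q_i^{-1}(B))$ has type $(u,J)$, where
\begin{gather*}
u(\al)=\prod_i\prod_{q_i(c)=\al}u_i(c)
\exp\Bigl(\sum_{d\in\cC_i\setminus\{c\}}J_i(c,d)\Bigr),\\
J(\al,\be)=\sum_i\ \sum_{q_i(c)=\al,\ q_i(d)=\be}J_i(c,d).
\end{gather*}
\end{propo}

\begin{proof}
Expand every factor of $M(B)$ in cumulants. A term of the product is a tuple of
partitions $\pi_i$ of the sets $q_i^{-1}(B)$. Attach to it the finest partition
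of $B$ such that each block of each $\pi_i$ is mapped into one block. Collecting
the terms with the same attached partition, we see that $M^{\mathrm c}(B)$ is
the sum of the terms for which this partition is $\{B\}$.

Bound each $|M_i^{\mathrm c}|$ by its tree sum. Apart from the product of the
$u_i(c)$, we get a sum over tuples of forests on the sets $q_i^{-1}(B)$ whose
edges, mapped to $B$, connect $B$. Every such tuple contains $|B|-1$ edges that
are mapped onto a spanning tree of $B$. The sum over these edges is $\cT_J(B)$.
The sum over all sets of further edges is at most
$\prod(1+J_i(c,d))\le\exp\sum J_i(c,d)$, taken over all $i$ and all pairs in
$q_i^{-1}(B)$.
\end{proof}

The next statement is a standard criterion for polymer systems, see \cite{GK},
\cite{Do}.

\begin{propo}\label{p-poly}
Let $w$ be a complex function on the nonempty subsets of a finite set $X$, such
that $\sum_{S\ni x}|w(S)|\,2^{|S|}\le1$ for every $x\in X$. For $U\subseteq X$,
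let $\Xi(U)$ be the sum of $\prod_i w(S_i)$ over all collections $\{S_i\}$ of
disjoint nonempty subsets of $U$. Then $\Xi(X)\ne0$.
\end{propo}

\begin{proof}
We have $\Xi(\varnothing)=1$. Let us prove by induction on $|U|$ that
$|\Xi(U)|\ge\frac12|\Xi(U\setminus x)|$ for $x\in U$. We have
$$
\Xi(U)=\Xi(U\setminus x)+\sum_{x\in S\subseteq U}w(S)\,\Xi(U\setminus S).
$$
By induction $|\Xi(U\setminus S)|\le2^{|S|-1}|\Xi(U\setminus x)|$. So the
modulus of the last sum is at most $\frac12|\Xi(U\setminus x)|$.
\end{proof}

\section{Generating function}\label{s-gene}

\begin{defin}
Let $t=(t_2,t_3,\dots)$ be a sequence of complex numbers, and put
$t_\rho=\prod_i t_{\rho_i}$. For $\la\vdash n$ put
$$
F_\la(t)=\sum_\rho\Ch_\rho(\la)\frac{t_\rho}{z_\rho},
$$
where $\rho$ runs over the partitions without parts equal to $1$. For a
symmetric function $g$, let $g\langle t\rangle$ be its value at $p_1=1$,
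$p_j=t_j$ $(j\ge2)$. Put $\varphi(l)=l!\,h_l\langle t\rangle$ for $l\ge0$, and
$\varphi(l)=0$ for $l<0$.
\end{defin}

\begin{propo}\label{p-dete}
\begin{itemize}
\item[a)] We have $\varphi(0)=1$, and for $l\ge1$
$$
\varphi(l)=\varphi(l-1)+\sum_{j=2}^lt_j\,(l-1\fd j-1)\,\varphi(l-j).
$$
\item[b)] Let $N\ge\ell(\la)$ and $l_i=\la_i+N-i$. Then
\begin{equation}\label{f-dete}
F_\la(t)=\frac{\det\bigl[(l_i\fd j)\,\varphi(l_i-j)\bigr]}
{\det\bigl[(l_i\fd j)\bigr]},\qquad 1\le i\le N,\quad 0\le j<N .
\end{equation}
\end{itemize}
\end{propo}

\begin{proof}
a) Multiply Newton's identity $lh_l=\sum_{j=1}^lp_jh_{l-j}$ by $(l-1)!$.

b) There are $(n\fd|\rho|)/z_\rho$ permutations in $S(n)$ with nontrivial cycle
type $\rho$. Hence the Frobenius formula gives
$F_\la(t)=s_\la\langle t\rangle/s_\la\langle0\rangle$. By the Jacobi--Trudi
formula, $s_\la=\pm\det[h_{l_i-j}]$, with a sign depending only on $N$. It
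remains to note that $l!\,h_{l-j}\langle t\rangle=(l\fd j)\varphi(l-j)$, and
that $\varphi(l)=1$ for $l\ge0$ when $t=0$.
\end{proof}

One may view $F_\la$ as the generating function of the shifted Schur functions.
Indeed, \cite[Theorem~8.1]{OO} gives
$F_\la(t)=\sum_\kappa s^*_\kappa(\la)s_\kappa$, where $s_\kappa$ is evaluated at
$p_1=0$, $p_j=t_j$. The projective counterparts of that theorem and of the
ratio of determinants for $s_\kappa^*$ are the dimension formula and the
Nimmo-type formula of \cite{Iv}.

\section{Interpolation property}\label{s-inte}

Formula \eqref{f-dete} involves $\varphi$ only at finitely many integers. We are
therefore free to extend its entries to complex arguments in any convenient
way.

\begin{propo}\label{p-inte}
Suppose that $N\ge1$ and
\begin{equation}\label{f-smal}
\sum_{j\ge2}|t_j|\,(48N)^{j-1}\le\frac1{30}.
\end{equation}
Then $\varphi(l)\ne0$ for $0\le l\le2N$. Moreover, there is a holomorphic
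function $v$ on the disc $|z|\le22N$, with $|v|\le1/29$, such that
$Y(z)=ze^{v(z)}$ satisfies
\begin{equation}\label{f-inte}
(l\fd j)\,\varphi(l-j)=\varphi(l)\,(l\mid Y)^j,
\qquad 0\le l\le2N,\quad 0\le j<N .
\end{equation}
\end{propo}

\begin{proof}
For $m=1,\dots,2N$, define a function $y_m$ on the disc $|z|\le24N-m$ by
$$
\frac1{y_m(z)}=1+\sum_{j=2}^mt_j\prod_{i=1}^{j-1}(z-i)\,y_{m-i}(z-i).
$$
The point $z-i$ lies in the domain of $y_{m-i}$, and $|z-i|\le24N$. Suppose that
the earlier functions are holomorphic and bounded by $2$. Then
$|1/y_m-1|\le1/30$ by \eqref{f-smal}. So $y_m$ is holomorphic and bounded by
$2$ as well, and $|\log y_m|\le1/29$.

We claim that $\varphi(l)\ne0$ and $y_m(l)=\varphi(l-1)/\varphi(l)$ for
$1\le l\le m$. Use induction on $m$. At $z=l$ the terms with $j>l$ vanish. For
$j\le l$ the product over $i$ equals $(l-1\fd j-1)\varphi(l-j)/\varphi(l-1)$,
by the induction hypothesis. Now Proposition~\ref{p-dete}a) gives
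$1/y_m(l)=\varphi(l)/\varphi(l-1)$, which proves the claim.

Put $v=\log y_{2N}$. For $j\le l$ the product in \eqref{f-inte} telescopes. For
$j>l$ both sides vanish, because $Y(0)=0$.
\end{proof}

\section{Vandermonde-type determinant}\label{s-Vand}

\begin{theor}\label{t-Vand}
Let $v$ be holomorphic on the disc $|z|\le22N$, with $|v|\le1/29$, and let
$Y(z)=ze^{v(z)}$. If $x_1,\dots,x_N$ are distinct and $|x_i|\le2N$, then
$$
\det\bigl[(x_i\mid Y)^j\bigr]_{1\le i\le N,\ 0\le j<N}\ne0 .
$$
\end{theor}

\begin{proof}
\emph{Majorants.} For a power series $g(z,w)=\sum g_{pq}z^pw^q$, put
$$
\overline g(r)=\sum|g_{pq}|\,(8N)^pr^q .
$$
Write $\ll$ for coefficientwise inequality of series in $r$. Clearly
$\overline{gh}\ll\overline g\,\overline h$. For $|x|\le2N$, put
$\Delta_xg=(g(z,w)-g(x,w))/(z-x)$. Since
$\Delta_xz^p=\sum_{i<p}z^ix^{p-1-i}$, we have
$\overline{\Delta_xg}\ll\overline g/(6N)$. Finally, $(w+1)^q-w^q$ has
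nonnegative coefficients. Therefore, if $\overline g\ll G$, then
\begin{equation}\label{f-diff}
\overline{g(z,w+1)-g(z,w)}\,(r)\le G(r+1)-G(r).
\end{equation}

\emph{The recursion.} Put $v_0(z,w)=v(z-w)$. For $0\le k<N$ define
\begin{gather*}
Y_k=(z-w)e^{v_k},\qquad Q_k=\Delta_{x_{k+1}}Y_k,\\
v_{k+1}(z,w)=v_k(z,w)+\log Q_k(z,w+1)-\log Q_k(z,w).
\end{gather*}
Let $r_k=3(N-k)$. We claim that these series are well defined and that
\begin{equation}\label{f-indu}
\overline{v_k}(r_k)\le\frac2{29}\Bigl(1+\frac1{4N}\Bigr)^k<\frac1{10},
\qquad 0\le k\le N .
\end{equation}
For $k=0$, write $v=\sum c_pz^p$. By Cauchy's inequalities,
$\overline{v_0}(3N)\le\sum|c_p|(11N)^p\le2/29$.

Assume \eqref{f-indu} for some $k<N$. Put $V=\overline{v_k}$, $E=e^{v_k}-1$ and
$x=x_{k+1}$. Then $Q_k-1=E+(x-w)\Delta_xE$, and hence
$$
\overline{Q_k-1}\ll\psi(r):=\frac{8N+r}{6N}\bigl(e^{V(r)}-1\bigr).
$$
For $0\le r\le r_k$ we have $(8N+r)/(6N)\le11/6$, $e^V\le1.11$ and
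$e^V-1\le1.06\,V$. So $\psi\le1/5$. In particular,
\begin{equation}\label{f-Qnon}
Q_k(z,w)\ne0\qquad\text{for }|z|\le8N,\ |w|\le r_k .
\end{equation}
Furthermore, $\overline{\log Q_k}\ll G:=-\log(1-\psi)$, and on $[0,r_k)$
$$
G'\le\frac54\Bigl(\frac{1.06\,V}{6N}+\frac{11}6\cdot1.11\,V'\Bigr)
\le\frac V{4N}+3V' .
$$
Take $r=r_{k+1}=r_k-3$. The function $V$ is increasing and convex, so
\eqref{f-diff} gives
\begin{align*}
\overline{v_{k+1}}(r)&\le V(r)+3\bigl(V(r+1)-V(r)\bigr)+\frac{V(r+1)}{4N}\\
&\le\Bigl(1+\frac1{4N}\Bigr)V(r+3).
\end{align*}
This proves \eqref{f-indu}.

\emph{Elimination.} Put
$$
D_k=\det\Bigl[\prod_{m=0}^{j-1}Y_k(x_i,m)\Bigr]_{k<i\le N,\ 0\le j<N-k},
\qquad D_N=1 .
$$
The determinant in the theorem is $D_0$. In $D_k$, going from right to left,
subtract $Y_k(x_{k+1},j)$ times column $j$ from column $j+1$. The first row
becomes $(1,0,\dots,0)$. The entry in row $i>k+1$ and column $j+1$ becomes
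$$
(x_i-x_{k+1})\,Q_k(x_i,j)\prod_{m<j}Y_k(x_i,m)
=(x_i-x_{k+1})\,Q_k(x_i,0)\prod_{m<j}Y_{k+1}(x_i,m),
$$
because $Y_{k+1}(z,w)=Y_k(z,w)Q_k(z,w+1)/Q_k(z,w)$. Thus
$$
D_k=D_{k+1}\prod_{i>k+1}(x_i-x_{k+1})\,Q_k(x_i,0).
$$
By \eqref{f-Qnon}, $D_0\ne0$.
\end{proof}

\begin{corol}\label{c-zero}
If $|t_j|\le(1500\,L(\la))^{1-j}$ for all $j\ge2$, then $F_\la(t)\ne0$.
\end{corol}

\begin{proof}
Take $N=L(\la)$. Then \eqref{f-smal} holds, and the numbers $l_i$ are distinct
and lie in $[0,2N]$. By \eqref{f-inte}, the numerator in \eqref{f-dete} equals
$\det[(l_i\mid Y)^j]\prod_i\varphi(l_i)$. It is nonzero by
Proposition~\ref{p-inte} and Theorem~\ref{t-Vand}.
\end{proof}

\section{Cumulants of characters}\label{s-cumu}

\begin{theor}\label{t-cumu}
There is an absolute constant $C_0\ge1$ with the following property. Let
$\la\vdash n$, and let $\cC$ be a set of disjoint nontrivial cycles in $S(n)$.
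Then the function $B\mapsto\hc^\la(\prod_{c\in B}c)$ on the subsets of $\cC$ has
type $(u,2/n)$, where
$$
u(c)=\bigl(C_0L(\la)/n\bigr)^{|c|}.
$$
\end{theor}

\begin{proof}
Put $L=L(\la)$. For $B\subseteq\cC$, let $\rho$ be the partition formed by the
lengths of the cycles in $B$, and let $k=|\rho|\le n$, $\ell=\ell(\rho)\le k/2$.
Our function is the product of
$$
M_1(B)=\frac{\Ch_\rho(\la)}{n^k}\qquad\text{and}\qquad
M_2(B)=\frac{n^k}{(n\fd k)} .
$$
We show that they have types $((6000L/n)^{|c|},1/n)$ and $(e^{5\|c\|},1/n)$.
The theorem then follows from Proposition~\ref{p-prod}.

\emph{The function $M_1$.} Write $\log F_\la(t)=\sum_\rho K_\rho t_\rho/z_\rho$.
By the exponential formula, $M_1^{\mathrm c}(B)=K_\rho/n^k$. Let $t$ lie in the
polydisc of Corollary~\ref{c-zero}. The polynomial
$\zeta\mapsto F_\la(\zeta t_2,\zeta^2t_3,\dots)$ has degree less than $n$,
constant term $1$, and no zeros with $|\zeta|\le1$. So all Taylor coefficients
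of its logarithm have modulus at most $n$. The coefficient of $\zeta^r$ is the
sum of $K_\rho t_\rho/z_\rho$ over $|\rho|-\ell(\rho)=r$. Cauchy's inequalities
in the variables $t_j$ now give
$$
|K_\rho|\le z_\rho\,n\,(1500L)^{k-\ell}.
$$
Also $z_\rho\le\ell!\prod_i\rho_i\le\ell^{\ell-2}4^{k-\ell}$. Hence
$|M_1^{\mathrm c}(B)|\le\ell^{\ell-2}n^{1-\ell}(6000L/n)^{k-\ell}$, as required.

\emph{The function $M_2$.} Order the cycles of $\cC$, and order the points that
they move so that each cycle is an interval. Attach to these points independent
exponential random variables $\xi_x$ with mean $1$. Put $S_c=\sum_{x\in c}\xi_x$,
and for cycles $c<d$ put
$$
U_c=\frac1n\sum_{y<x,\ x,y\in c}\xi_x,\qquad U_{cd}=\frac{\|c\|\,S_d}n .
$$
Since $\mathbb E\,e^{i\xi_x/n}=(1-i/n)^{-1}$ for integers $0\le i<n$, we have
$$
M_2(B)=\mathbb E\prod_{c\in B}e^{U_c}\prod_{c<d,\ c,d\in B}e^{U_{cd}} .
$$
Substitute $e^{U_{cd}}=1+(e^{U_{cd}}-1)$ and expand into a sum over graphs on
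$B$. Different components of a graph involve independent variables, so
\begin{equation}\label{f-conn}
M_2^{\mathrm c}(B)=\mathbb E\prod_{c\in B}e^{U_c}
\sum_{\Gamma\text{ connected}}\ \prod_{cd\in\Gamma}(e^{U_{cd}}-1).
\end{equation}
In particular, $0\le M_2^{\mathrm c}(B)\le M_2(B)\le k^k/k!\le e^k$. If
$k\ge n/4$, this is enough, because
$$
\ell^{\ell-2}n^{1-\ell}\ge n^{-1}(\ell/n)^\ell\ge n^{-1}e^{-n/e}
\ge e^{-n}\ge e^{-4k}.
$$

Let $k<n/4$, and put $S=\sum_{c\in B}S_c$. The sum of all the $U_c$ and $U_{cd}$
in \eqref{f-conn} is at most $kS/n\le S/4$. Every connected graph contains a
spanning tree, and $e^U-1\le Ue^U$. Hence
$M_2^{\mathrm c}(B)\le\mathbb E\,e^{S/4}\,\cT_U(B)$. We have
$U_{cd}\le y_cy_d/n$ with $y_c=\|c\|+S_c$, and $\sum_{c\in B} y_c=k+S$. By
Cayley's formula, the inequality of the means and the bound $x\le8e^{x/8}$,
$$
\cT_U(B)\le\ell^{\ell-2}n^{1-\ell}\Bigl(\frac{k+S}\ell\Bigr)^{2\ell}
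\le\ell^{\ell-2}n^{1-\ell}\,64^\ell e^{(k+S)/4}.
$$
Finally, $\mathbb E\,e^{S/2}=2^k$ and $64^\ell e^{k/4}2^k\le e^{5k}$.
\end{proof}

For bounded $k$ and diagrams of width $O(\sqrt n)$, estimates of this order go
back to \cite{Bi}, \cite{Sn}. We need them for all $k\le n$.

\section{Wreath product formula}\label{s-wrea}

In this section $\mu\vdash a$, $\nu\vdash b$ and $\la\vdash n=ab$ are fixed.

\begin{defin}\label{d-wrea}
Divide $\{1,\dots,n\}$ into $a$ \emph{blocks} of size $b$. Let $W$ be the group
of permutations that map blocks to blocks; its order is $a!\,(b!)^a$. An element
$g\in W$ induces a permutation $\tau(g)\in S(a)$ of the blocks. If $c$ is a cycle
of $\tau(g)$ of length $j_c\ge1$, let $\ga_c\in S(b)$ be the restriction of
$g^{j_c}$ to one block of $c$. Its cycle type does not depend on the block. Put
\begin{gather*}
\Phi(g)=\hc^\la(g)\,\hc^\mu(\tau(g))
\prod_c\frac{\chi^\nu(\ga_c)}{(f^\nu)^{j_c}},\qquad
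\deg g=|\tau(g)|+\sum_c|\ga_c|,\\
Z(\zeta)=\sum_{g\in W}\Phi(g)\,\zeta^{\deg g}=\sum_rZ_r\zeta^r .
\end{gather*}
\end{defin}

A cycle of $\ga_c$ of length $i$ corresponds to a cycle of $g$ of length $ij_c$.
Hence $|g|=b|\tau(g)|+\sum_c|\ga_c|$. So $Z$ is a real polynomial of degree less
than $n$, and $Z(0)=1$. Given $c$ and $\ga_c$, the restriction of $g$ to the
blocks of $c$ can be chosen in $(b!)^{j_c-1}$ ways.

\begin{propo}\label{p-wrea}
We have
$$
\pl(\la;\mu,\nu)=\frac{f^\la f^\mu(f^\nu)^a}{a!\,(b!)^a}\,Z(1).
$$
\end{propo}

\begin{proof}
By the definition of plethysm,
$$
s_\mu[s_\nu]=\frac1{a!}\sum_{\tau\in S(a)}\chi^\mu(\tau)\prod_cp_{j_c}[s_\nu],
\qquad
p_j[s_\nu]=\frac1{b!}\sum_{\ga\in S(b)}\chi^\nu(\ga)\,p_j[p_\ga],
$$
where $p_\ga$ is the power sum function of the cycle type of $\ga$. By the
remarks above, $s_\mu[s_\nu]$ is the average over $g\in W$ of
$\chi^\mu(\tau(g))\prod_c\chi^\nu(\ga_c)\,p_g$. Take the scalar product with
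$s_\la$.
\end{proof}

\begin{theor}\label{t-wrea}
There is an absolute constant $A\ge1$ such that $Z(\zeta)\ne0$ for
$|\zeta|\le1/\ep$, where
\begin{equation}\label{f-epsi}
\ep=A\theta+L(\mu)(A\theta)^b,\qquad\theta=L(\la)/a .
\end{equation}
\end{theor}

\begin{proof}
\emph{Atoms.} An \emph{inner atom} is a nontrivial cycle contained in one block.
An \emph{outer atom} is an element $\al\in W$ such that $\tau(\al)$ has exactly
one nontrivial cycle and $\al$ fixes all points of the blocks outside this cycle.
A \emph{family} is a set of atoms with disjoint supports. Multiplication is a
bijection from families to elements of $W$, and $\deg$ is additive on a family.
So $\Phi$ is a function on families, and its cumulant $\Phi^{\mathrm c}(B)$ is
defined for every nonempty family $B$. Put
$$
w(S)=\sum_B\Phi^{\mathrm c}(B)\,\zeta^{\deg B},
$$
where $B$ runs over the families with support $S$. Then $Z(\zeta)$ is the sum
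$\Xi(\{1,\dots,n\})$ of Proposition~\ref{p-poly}. We verify the hypothesis of
that proposition.

\emph{Cumulants of $\Phi$.} On the subsets of a given family, $\Phi$ is the
product of the following functions:
\begin{enumerate}
\item $\hc^\la$, as a function of the nontrivial cycles of the atoms;
\item $\hc^\mu$, as a function of the cycles $\tau(\al)$ of the outer atoms;
\item for each block, $\hc^\nu$ as a function of the inner atoms in this block;
\item the product of $\chi^\nu(\ga_c)/(f^\nu)^{j_c}$ over the outer atoms.
\end{enumerate}
The last function has type $(1,0)$. Theorem~\ref{t-cumu} applies to the others,
with edge weights $2/n$, $2/a$ and $2/b$. In each case the weights of the edges
at one cycle add up to at most $1$. Note also that $L(\nu)\le b$, and that
$1/a\le\|\al\|\|\be\|/n$ for outer atoms $\al,\be$. By
Proposition~\ref{p-prod}, $\Phi$ has type $(u,J)$, where
$$
u(\al)=\Bigl(\frac{C_1L(\la)}n\Bigr)^{|\al|}
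\Bigl(\frac{L(\mu)}a\Bigr)^{|\tau(\al)|},\qquad
J(\al,\be)=\frac{4\|\al\|\|\be\|}n+\frac{2\,\delta(\al,\be)}b .
$$
Here $C_1=(eC_0)^2$, and $\delta(\al,\be)$ equals $1$ for two inner atoms in the
same block and $0$ otherwise.

\emph{Atoms through a point.} Put $C_2=(2e)^2C_1$ and $A=22C_2$, and let
$|\zeta|\le1/\ep$. Define
$$
R(\al)=(2e)^{\|\al\|}|\zeta|^{\deg\al}u(\al)
\le\Bigl(\frac{C_2L(\la)}n\Bigr)^{|\al|}
\Bigl(\frac{L(\mu)}a\Bigr)^{|\tau(\al)|}|\zeta|^{\deg\al}.
$$
We claim that, for every point $x$,
\begin{equation}\label{f-poin}
\sum_{\al\text{ moves }x}R(\al)\le\frac15 .
\end{equation}
At most $b^{j-1}$ inner atoms of length $j$ move $x$. Since
$C_2\theta|\zeta|\le1/22$, the inner atoms contribute at most
$\sum_{j\ge2}(C_2\theta|\zeta|)^{j-1}\le1/21$.

An outer atom that moves $x$ and $j$ blocks is specified by one of at most
$a^{j-1}$ cycles of blocks, by $\ga\in S(b)$, and by one of $(b!)^{j-1}$ further
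choices. For this atom $|\al|=b(j-1)+|\ga|$ and $\deg\al=j-1+|\ga|$. We have
$$
\sum_{\ga\in S(b)}\Bigl(\frac{C_2L(\la)|\zeta|}n\Bigr)^{|\ga|}
=\prod_{i=1}^{b-1}\Bigl(1+\frac{iC_2L(\la)|\zeta|}n\Bigr)\le2^b ,
$$
and $b!\,(L(\la)/n)^b\le\theta^b$. So the outer atoms contribute at most
$$
\sum_{j\ge2}\bigl(|\zeta|\,L(\mu)(2C_2\theta)^b\bigr)^{j-1}
\le\sum_{j\ge2}11^{1-j}=\frac1{10}.
$$
This proves \eqref{f-poin}.

\emph{Summation over trees.} Sum \eqref{f-poin} over all points, and also over
the points of one block. For every atom $\al$ this gives
\begin{equation}\label{f-neig}
\sum_\be J(\al,\be)R(\be)\le\frac{4\|\al\|}5+\frac25\le\|\al\| .
\end{equation}
Consider the trees with root $\al$ and height at most $h$ whose vertices are
distinct atoms. Give each edge the weight $J$, and give each vertex $\be$ other
than the root the weight $e^{-\|\be\|}R(\be)$. Let $T_h(\al)$ be the total weight
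of these trees. Then $T_0(\al)=1$ and
$$
T_{h+1}(\al)\le\prod_\be\bigl(1+J(\al,\be)\,e^{-\|\be\|}R(\be)\,T_h(\be)\bigr).
$$
By \eqref{f-neig} and induction, $T_h(\al)\le e^{\|\al\|}$ for all $h$.

Now bound $|\Phi^{\mathrm c}(B)|$ by its tree sum, and root each tree at the atom
that moves $x$. We obtain
$$
\sum_{S\ni x}|w(S)|\,2^{|S|}
\le\sum_{\al\text{ moves }x}e^{-\|\al\|}R(\al)\sup_hT_h(\al)\le\frac15 .
$$
Proposition~\ref{p-poly} gives $Z(\zeta)\ne0$.
\end{proof}

\section{Plethysm coefficients}\label{s-plet}

\begin{defin}
Define $\om_r$ by the formal identity $\log Z(\zeta)=\sum_{r\ge1}\om_r\zeta^r$.
Thus $\om_1=Z_1$ and $\om_2=Z_2-Z_1^2/2$. In general, $\om_r$ involves only the
elements of $W$ with $\deg g\le r$.
\end{defin}

An element of degree $1$ is either a transposition inside a block or an
involution that exchanges two blocks. Hence, for $a,b\ge2$,
$$
\om_1=a\binom b2\,\hc^\la(2)\,\hc^\nu(2)
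+\binom a2\frac{b!}{f^\nu}\,\hc^\la(2^b)\,\hc^\mu(2).
$$

\begin{theor}\label{t-main}
Let $\mu\vdash a$, $\nu\vdash b$ and $\la\vdash n=ab$. Suppose that the number
$\ep$ in \eqref{f-epsi} is less than $1$. Then
$$
\pl(\la;\mu,\nu)=\frac{f^\la f^\mu(f^\nu)^a}{a!\,(b!)^a}\,
\exp\sum_{r\ge1}\om_r,\qquad|\om_r|\le\frac{n\ep^r}r .
$$
The exponential factor lies between $(1-\ep)^n$ and $(1+\ep)^n$.
\end{theor}

\begin{proof}
By Theorem~\ref{t-wrea}, $Z(\zeta)=\prod_i(1-x_i\zeta)$, with fewer than $n$
factors and with $|x_i|<\ep$. So $\om_r=-\frac1r\sum_ix_i^r$, and the series for
$\log Z$ converges at $\zeta=1$. The $\om_r$ are real, so $Z(1)>0$ and
$Z(1)=\prod_i|1-x_i|$. Apply Proposition~\ref{p-wrea}.
\end{proof}

For example, let $b\ge3$ be fixed and $L(\la)=O(\sqrt n)$. Then
$\ep=O(n^{-1/2})$, uniformly in $\mu$ and $\nu$. So the two terms $\om_1,\om_2$
give $\pl(\la;\mu,\nu)$ with relative error $O(n^{-1/2})$.

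\begin{corol}\label{c-posi}
Put $\eta=1/(3A)$. If $L(\la)L(\mu)^{1/b}\le\eta a$, then $\pl(\la;\mu,\nu)>0$.
In particular, if $L(\la)\le\eta a^{1-1/b}$, then $s_\la$ occurs in
$s_\mu[s_\nu]$ for all $\mu\vdash a$ and $\nu\vdash b$.
\end{corol}

\begin{proof}
Both summands of $\ep$ are at most $1/3$. For the second assertion, use
$L(\mu)\le a$.
\end{proof}

Since $L(\la)^2\ge ab$, the second assertion is vacuous unless
$ab\le a^{2-2/b}$. Whenever this inequality holds, the assertion is sharp up to
the constant.

\begin{propo}\label{p-shar}
Let $a\ge2$ and $ab\le a^{2-2/b}$. Then there is $\la\vdash ab$ with
$L(\la)\le7a^{1-1/b}$ such that $s_\la$ does not occur in $e_a[e_b]$.
\end{propo}

\begin{proof}
Let $r$ be the largest integer with $\binom rb<a$. Then $r\ge b$ and
$$
(r/b)^b<a\le\binom{r+1}b\le(2er/b)^b .
$$
So $r<ba^{1/b}\le a^{1-1/b}$ and $ab/r\le2ea^{1-1/b}$. Choose $\la\vdash ab$ with
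at most $r$ rows and with $\la_1=\lceil ab/r\rceil$. Then
$L(\la)\le7a^{1-1/b}$. In $r$ variables $s_\la\ne0$, while $e_a[e_b]=0$, because
$e_b$ has fewer than $a$ monomials.
\end{proof}

\begin{corol}\label{c-almo}
Let $n=ab\to\infty$, and let $\la$ be a uniformly random partition of $n$.
\begin{itemize}
\item[a)] If $3\le b\le(\eta/e)\sqrt n/\log n$, then with probability tending to
$1$ the function $s_\la$ occurs in $s_\mu[s_\nu]$ for all $\mu\vdash a$ and
$\nu\vdash b$.
\item[b)] If $b\le2$ or $b\ge3\sqrt n/\log n$, then the probability that $s_\la$
occurs in $h_a[h_b]$ tends to $0$.
\end{itemize}
\end{corol}

\begin{proof}
By the theorem of Erd\H os and Lehner \cite{EL}, the ratio
$\ell(\la)/(\sqrt n\log n)$ tends in probability to $\sqrt6/(2\pi)$, which lies
between $1/3$ and $1$. By conjugation, the same holds for $\la_1$.

a) If $b\ge\log n$, then $a^{1/b}\le e$, and so
$\eta a^{1-1/b}\ge\sqrt n\log n$. If $3\le b<\log n$, then
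$a^{1-1/b}\ge(n/\log n)^{2/3}$, and the same inequality holds for large $n$.
Apply Corollary~\ref{c-posi}.

b) The constituents of $h_a[h_b]$ occur in $h_b^a$, so they have at most $a$
rows. If $b\ge3\sqrt n/\log n$, then $a\le\frac13\sqrt n\log n$. The constituents
of $h_a[h_2]$ have even rows \cite[Ch.~I, \S8]{Ma}, and such partitions form a
vanishing proportion. The case $b=1$ is trivial.
\end{proof}

\section{Invariants of forms}\label{s-inva}

\begin{defin}
Let $I(a,b,m)$ be the dimension of the space of $SL(m)$-invariant homogeneous
polynomials of degree $a$ in the coefficients of a complex form of degree $b$ in
$m$ variables. Call $a$ \emph{admissible} if $k=ab/m$ is an integer. Then
$I(a,b,m)=\pl((k^m);(a),(b))$. If $a$ is not admissible, then $I(a,b,m)=0$.
\end{defin}

\begin{theor}\label{t-inva}
There is an absolute constant $C$ such that the following holds for $b\ge3$ and
$m\ge Cb^2$.
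\begin{itemize}
\item[a)] $I(a,b,m)>0$ for every admissible $a\ge Cm^{b/(b-1)}$.
\item[b)] If $b$ is odd, then $I(a,b,m)=0$ for $0<a<(m/e)^{b/(b-1)}$.
\end{itemize}
Thus, for odd $b$, the least positive degree of an invariant lies between two
absolute constant multiples of $m^{b/(b-1)}$.
\end{theor}

\begin{proof}
a) Put $C=16\eta^{-3}$ and $a_*=(m/\eta)^{b/(b-1)}$. Then
$m\le a_*\le\eta^{-3/2}m^{b/(b-1)}$. The admissible degrees are the multiples of
$m/\gcd(m,b)$. Let $a_0$ be the least of them with $a_0\ge a_*$; then
$a_0\le2a_*$. For admissible $a$ with $a_0\le a<2a_0$ we have
$$
k=ab/m\le4\eta^{-3/2}b\sqrt m\le m .
$$
So the rectangle $(k^m)$ has width $m\le\eta a^{1-1/b}$, and $I(a,b,m)>0$ by
Corollary~\ref{c-posi}. Every larger admissible degree differs from one of these
by a multiple of $a_0$, and a product of nonzero invariants is nonzero.

b) For odd $b$, the standard involution of the algebra of symmetric functions
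takes $h_a[h_b]$ to $e_a[e_b]$, see \cite[Ch.~I, \S8]{Ma}. So if $I(a,b,m)>0$,
then $s_{(m^k)}$ occurs in $e_a[e_b]$, and $e_a[e_b]$ is nonzero in $k$
variables. This forces $a\le\binom kb\le(ek/b)^b=(ea/m)^b$.
\end{proof}

Part b) is elementary; the content of the theorem is part a). We finish with an
example in which the expansion of Theorem~\ref{t-main} can be summed
explicitly.

\begin{theor}
Let $m\to\infty$ through multiples of $3$, and put $a=m^2/3$. Then
$$
I(a,3,m)=\frac{f^{(m^m)}}{6^a\,a!}\,\exp\Bigl(-\frac19+O\Bigl(\frac1m\Bigr)\Bigr).
$$
\end{theor}

\begin{proof}
Here $\la=(m^m)$, $n=m^2$ and $\ep=O(1/m)$. So $\sum_{r\ge3}|\om_r|=O(1/m)$.
Since $\la$ is self-conjugate, $\hc^\la$ vanishes on odd permutations. Hence
$\om_1=0$ and $\om_2=Z_2$. The elements of $W$ of degree $2$ are counted by cycle
type in the following table.
$$
\begin{array}{c|cccccc}
\text{type}&(3)&(2^2)&(3^3)&(4,2)&(2^4)&(2^6)\\ \hline
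\text{number}&2a&9\binom a2&72\binom a3&O(n^2)&O(n^3)&O(n^4)
\end{array}
$$
By Theorem~\ref{t-cumu}, the cumulant of $\ell$ cycles with product $\si$ is
$O(n^{1-\ell-|\si|/2})$ for bounded $|\si|$. It vanishes for a single cycle of
even length. So the values of $\hc^\la$ on the last three types are $O(n^{-3})$,
$O(n^{-4})$ and $O(n^{-6})$, and these types contribute $O(1/n)$. Likewise,
$\hc^\la(3^3)=\hc^\la(3)^3+O(n^{-4})$.

Let $\Sigma_\rho$ be the scalar by which the class sum of type $\rho$ acts in the
module $\la$. It is classical that $\Sigma_3$ equals the sum of the squares of
the contents of $\la$ minus $\binom n2$, and that
$\Sigma_2^2=\binom n2+3\Sigma_3+2\Sigma_{2,2}$. For the square, $\Sigma_2=0$ and
the sum of the squared contents is $n(n-1)/6$. This gives
$$
\hc^\la(3)=-\frac1{n-2},\qquad\hc^\la(2^2)=\frac2{(n-2)(n-3)} .
$$
Therefore $Z_2=-\frac23+1-\frac49+O(1/n)=-\frac19+O(1/n)$.
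\end{proof}

One may compare this constant with the factor $e^{-1/3}$ found in \cite{Sl} for
the Kronecker coefficient of three squares.

\end{document}
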